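\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}[Pro]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Pro]{Definition}
\newtheorem{Rem}[Pro]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\S}{\mathbb S}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Smoothable special Lagrangian cones of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that special Lagrangian cones in $\C^3$ with connected links of every genus arise as limits of smooth special Lagrangian threefolds. For each $g\geq2$ we construct complete special Lagrangian immersions of the open handlebody of genus $g$ with one asymptotically conical end. For infinitely many $g$ we construct one-ended examples in which both the threefold and its link are embedded. The main step is a smoothing theorem for cones whose links consist of great spheres joined by thin necks.
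\end{abstract}
\maketitle

\section{Introduction}

To compactify a moduli space of special Lagrangian submanifolds in a Calabi--Yau threefold, one has to know which singularities can form in a limit of smooth ones. This question underlies the Strominger--Yau--Zaslow conjecture \cite{SYZ} and Joyce's theory of conical singularities \cite{J4}. Its local form is the following. Given a special Lagrangian cone $C\subset\C^3$, is there a smooth, properly immersed special Lagrangian threefold $N$ asymptotic to $C$? Here \emph{asymptotic with rate $\lambda<2$} means that outside a compact set $N$ is a single graph over $C$, of height $O(|z|^{\lambda-1})$ and slope $O(|z|^{\lambda-2})$. The dilates $\tau N$ then converge to $C$ as $\tau\to0$, and we call $N$ a \emph{smoothing} of $C$. This smoothing problem was formulated by Haskins and Pacini \cite{HP} after a question of Schoen. They found obstructions in higher dimensions, and showed that in $\C^3$ the purely Lagrangian problem is always solvable.

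The link of $C$ is a special Legendrian surface in $\S^5$. In genus zero the cone is a plane. In genus one, the Harvey--Lawson cone is smoothed by solid tori \cite{HL}, and Joyce smoothed further torus cones by evolving quadrics and by ruled threefolds \cite{J2,J3}. Cones of higher genus are much harder to find. Haskins and Kapouleas \cite{HK} constructed immersed links of every odd genus. The first embedded links of higher genus, which are Fermat curves of large degree, are due to Heller, Ouyang and Pedit \cite{HOP}.

These results leave open whether a smooth special Lagrangian can degenerate to a cone of higher genus. A construction of Castro--Urbano, Haskins and Joyce smooths $C\cup e^{i\pi/3}C$ for any $C$, but it has two ends \cite[Theorem 6.4]{J1}. The higher genus fillings of Treumann and Zaslow \cite{TZ} are Lagrangian, and are not known to be special. To our knowledge, no cone in $\C^3$ with connected link of genus at least two was known to have a smoothing. We prove that such cones exist in every genus.

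\begin{The}\label{A}
For every $g\geq2$ there are somewhere injective special Legendrian immersions of the closed surface of genus $g$ into $\S^5$, of arbitrarily large area, whose cones are smoothable. The smoothings are proper special Lagrangian immersions of the open handlebody of genus $g$, of rate $3/2$.
\end{The}

\begin{The}\label{B}
For every sufficiently large odd $n$ there is an embedded connected special Legendrian surface $\Sigma_n\subset\S^5$ of genus $4n^2+1$ whose cone has a properly embedded smoothing. In particular, isolated singularities with connected links of arbitrarily large genus are limits of smooth embedded special Lagrangian threefolds in $\C^3$.
\end{The}

Both results follow from Theorem \ref{C}, a smoothing theorem which assumes no symmetry and no bound on area or genus. Theorem \ref{A} includes the existence of cones in the genera missed by \cite{HK,HOP}, such as genus two. We do not claim that its links are embedded, or that the rate can be made nonpositive.

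We also do not decide whether the Fermat cones are smoothable. They have no smoothing that keeps their symmetries. Indeed, the automorphism $[x,y,z]\mapsto[e^{2\pi i/k}x,y,z]$, $k\geq3$, rotates by the same angle at all its fixed points, whereas a fixed arc in a filling would join points with opposite angles.

\medskip\noindent{\bf Overview.}
Our links consist of nearly totally geodesic spheres joined by thin necks. In the cone, each neck joins two $3$-planes along a ray. We make the neck stop at distance one from the origin by replacing it with one of Joyce's evolving hyperboloids, described in Section \ref{sec:eq}. The planes then pass smoothly through the origin, and the result is a handlebody.

The links are constructed in Section \ref{sec:links}. The idea of attaching chains of spheres to a central sphere, and of dislocating them to remove a cokernel, comes from \cite{HK}. Here the chains are exact quadric cones ending on a common mirror, which removes the restriction on the parity of $g$. Reflection in such mirrors was proposed earlier by Wang \cite{W}.

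Section \ref{sec:smooth} corrects the approximate handlebody. The necks are noncompact, they degenerate further at their tips, and the error is only logarithmically small relative to them. We control the tips by lifting the Laplace equation to a four-dimensional product. Section \ref{sec:emb} proves Theorem \ref{B}. A maximum principle confines all self-intersections to the coordinate axes. We make them transverse by varying periods, and remove them with Lawlor necks.

\section{The fundamental equations and the quadric necks}\label{sec:eq}

\subsection{Lagrangian graphs}
A Lagrangian immersion $F$ into $\C^3$ has an angle $\Theta\in\R/\pi\Z$, defined by $F^*(dz_1\wedge dz_2\wedge dz_3)=\pm e^{i\Theta}\mathrm{vol}$. It is special Lagrangian for one orientation exactly when $\Theta=0$. Let $A$ be the second fundamental form, $\mathfrak c=\langle A(\cdot,\cdot),J\cdot\rangle$ the cubic form, and $\Lambda=\frac12\langle Jz,dz\rangle$ the Liouville form. For a tangent field $v$,
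\[
(F+Jv)^*\Lambda=F^*\Lambda+\tfrac12d\langle F,v\rangle-v^\flat+\tfrac12\mathfrak c(v,v,\cdot).
\]
Given a small closed $1$-form $\zeta$, solve $v^\flat-\frac12\mathfrak c(v,v,\cdot)=\zeta$ pointwise. Then $F+Jv$ is Lagrangian, and we call it the \emph{graph} of $\zeta$. This construction commutes with dilations, unitary maps and anti-unitary maps, provided the latter act on forms and potentials with an extra sign.

A \emph{scale} is a positive function $\ell$ such that $F/\ell(p)$ has bounded geometry of all orders on a ball of fixed radius about each $p$, with $\ell\asymp\ell(p)$ there. We write $|\cdot|_k$ for the $C^{k,1/2}$ norm on that ball in the rescaled metric. We call $\ell^{-2}|\zeta|_1$ the \emph{relative size} of $\zeta$. For small relative sizes, the angle of the graph satisfies
\begin{equation}\label{Q}
\begin{gathered}
\Theta(\zeta)=\Theta(0)+\operatorname{div}\zeta+Q(\zeta),\qquad Q(0)=0,\\
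\ell^2|Q(\zeta)-Q(\zeta')|_0\lesssim\ell^{-2}(|\zeta|_1+|\zeta'|_1)\,|\zeta-\zeta'|_1 .
\end{gathered}
\end{equation}
On a cone, with $\zeta=d(|z|^2u)$, the linear term is $(\Delta+6)u$ on the link. On an asymptotically conical manifold, $C^k_\gamma$ denotes the space of functions with $|u|_k\lesssim(1+|z|)^\gamma$.

\subsection{Evolving quadrics}
Consider the system
\begin{equation}\label{ode}
w_1'=\overline{w_2w_3},\qquad w_2'=\overline{w_1w_3},\qquad w_3'=-\overline{w_1w_2}.
\end{equation}
By \cite{J2}, the map $(t,x)\mapsto(w_1x_1,w_2x_2,w_3x_3)$ is special Lagrangian when $x$ ranges over a level set of $x_3^2-x_1^2-x_2^2$. We fix the conserved quantities by
\[
\Im(w_1w_2w_3)=\eps,\quad |w_1|^2=\alpha^2+\eta,\quad |w_2|^2=\alpha^2-\eta,\quad |w_3|^2=1-\alpha^2,
\]
where $\alpha=\alpha(t)>0$, $\eps>0$ is small and $|\eta|\leq\eps^{5/2}$. Then
\begin{equation}\label{first}
((\alpha^2)')^2=4\big((\alpha^4-\eta^2)(1-\alpha^2)-\eps^2\big),\qquad(\arg w_j)'=\mp\eps/|w_j|^2,
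\end{equation}
with the plus sign for $j=3$. Thus $\alpha$ is periodic and $|\alpha'|\leq\alpha$.

Put a minimum of $\alpha$, a \emph{waist}, at $t=0$. The phases $\varphi_j=\arg w_j(0)$ add up to $\pi/2$, and $w_j(-t)=e^{2i\varphi_j}\overline{w_j(t)}$. So the waist lies on a \emph{mirror} $\diag(e^{i\varphi_j})\R^3$, and reflection in the mirror is a symmetry.

Fix $\alpha_0\in(0,\frac18]$, and let $T>0$ be the first time at which $\alpha=4\alpha_0$ when $\eta=0$. For $\alpha\leq\frac12$ the right side of the first equation in \eqref{first} equals $4(\alpha^4-\alpha(0)^4)(1+O(\alpha^2))$. Hence
\[
T=\tfrac12\log(1/\eps)+O(1),\qquad\alpha^2\asymp\eps\cosh2t\quad(|t|\leq T),
\]
and $\alpha^2/\eps\to\cosh2t$ locally as $\eps\to0$.

For fixed $c>0$, the part $\{\alpha\geq c\}$ of a period has bounded length. On it $\arg w_1$ and $\arg w_2$ vary by $O(\eps)$, and $w_1w_2w_3$ is real up to $\eps$. So this part of the threefold is a graph of relative size $O(\eps)$ over a special Lagrangian plane, and $\arg w_3$ increases by $\pi+O(\eps)$ across it. By \eqref{first}, the increase of $\arg w_3$ is
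\begin{equation}\label{phase}
\eps T(1+o(1))\ \text{ on }[0,T],\qquad\pi+2\eps T(1+o(1))\ \text{ on a period}.
\end{equation}

\subsection{The model neck}
Take $\eta=0$, $w_1=w_2$ and $|t|\leq T$. Let $M$ be the threefold obtained from
\[
x=(\sinh s\cos\theta,\ \sinh s\sin\theta,\ \cosh s)\in H^2,
\]
and let $M_\infty$ be its asymptotic cone, obtained from $x=x_3(\cos\theta,\sin\theta,1)$. The \emph{tip} of $M$ is the point $s=t=0$. With $D^2=\sinh^2s+\alpha^2$, the metric of $M$ is
\[
D^2(ds^2+\alpha^2dt^2)+\alpha^2\sinh^2s\,d\theta^2 .
\]
The function $\ell=\alpha D$ is a scale. To see this, use the coordinates $(t,\theta,s/\alpha(p))$ where $s\gtrsim\alpha$, and $(t,x_1/\alpha(p),x_2/\alpha(p))$ where $s\lesssim\alpha$. Moreover
\begin{equation}\label{lap}
\ell^2\Delta=\alpha^2\Delta_{H^2}+\partial_t^2+\partial_\theta^2 .
\end{equation}

The two ends $t=\pm T$ lie within $O(\eps)$ of two planes. By \eqref{phase}, the characteristic angles of these planes are $\frac\pi2+o(1)$, $\frac\pi2+o(1)$ and $2\eps T(1+o(1))$. For $|t|\geq T/2$ the slope of $M$ over the corresponding plane is $O(\sqrt\eps)$. Up to the same relative error, the projection to that plane is the map
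\begin{equation}\label{prolate}
(\alpha x_1,\ \alpha x_2,\ \sqrt{1-\alpha^2}\,x_3)
\end{equation}
defining prolate spheroidal coordinates. As $\eps\to0$ the waist collapses to a ray starting at $e_3$, and near $e_3$ the distance to $e_3$ is comparable to $D^2$.

Near the waist there are two rescaled limits. Away from the tip we obtain $\R\times\mathrm{Cat}$, where $\mathrm{Cat}=(\R\times\S^1,\cosh2t\,(dt^2+d\theta^2))$. At the tip, with $y=(x_1+ix_2)/\sqrt\eps$, the Laplace equation becomes
\begin{equation}\label{tip}
\cosh(2t)\,\Delta_yu+\partial_t^2u+\partial_\theta^2u=0,\qquad\theta=\arg y .
\end{equation}

\begin{Lem}\label{liou}
Bounded harmonic functions on $\R\times\mathrm{Cat}$ are constant. The space $\mathcal K$ of solutions of \eqref{tip} on $\C\times\R$ with $|u|\lesssim(|y|+e^{|t|})^3$ has dimension at most $8$.
\end{Lem}
\begin{proof}
A harmonic function of polynomial growth on $\R^d\times\mathrm{Cat}$ is a polynomial in the $\R^d$ variables. Indeed, its derivatives in these variables are harmonic, and each use of the Caccioppoli inequality gains a factor $R^{-2}$ on balls of radius $R$. The first claim follows, since $\mathrm{Cat}$ is conformally a cylinder.

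If $u\in\mathcal K$, then $u(e^{i\theta'}y,t)$ is harmonic on $\R^2\times\mathrm{Cat}$, with $\theta'$ the angle on $\mathrm{Cat}$. Therefore
\[
u=\sum_{j+k\leq3}f_{jk}(t)\,y^j\bar y^k,\qquad|f_{jk}|\lesssim e^{(3-j-k)|t|}.
\]
The coefficients of top degree solve $f''=(j-k)^2f$. In degrees $3,2,1,0$, the possible top parts thus form spaces of real dimension at most $0,2,4,2$.
\end{proof}

\section{Construction of thin special Legendrian surfaces}\label{sec:links}

\begin{Def}\label{thin}
Consider a sequence of closed connected immersed special Legendrian surfaces $\Sigma$, together with numbers $\eps\to0$. It is \emph{thin} if, for a fixed $\alpha_0$, each $\Sigma$ contains disjoint annuli, its \emph{necks}, such that the following hold with uniform constants for each $k$.
\begin{enumerate}
\item The cone over each neck is the graph of $d(x_3^2u_0(t,\theta))$ over a special Lagrangian unitary image of $M_\infty$, and $|\partial^ku_0|\lesssim\eps\alpha^{5/2}$.
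\item Remove the part $\{\alpha<\alpha_0\}$ of each neck. The cone over each remaining component is the graph of $dh$ over a domain in a special Lagrangian plane $\Pi$, where $h$ is homogeneous and $|\nabla^kh|\lesssim\eps|x|^{2-k}$.
\end{enumerate}
\end{Def}

\begin{Pro}\label{links}
For every $g\geq2$ there is a thin sequence of somewhere injective surfaces of genus $g$ whose areas tend to infinity.
\end{Pro}

Throughout, $\chi=\chi(\alpha)$ is a cutoff function equal to $1$ for $\alpha\leq2\alpha_0$ and to $0$ for $\alpha\geq3\alpha_0$.

\subsection{The initial surfaces}
Let $H\subset\mathrm O_3$ be generated by the rotation through $2\pi/(g+1)$ about $e_3$ and by $x_2\mapsto-x_2$. The $H$-invariant kernel of $L_0=\Delta_{\S^2}+6$ is spanned by $Y=3x_3^2-1$. Let $p=(\sin\beta,0,\cos\beta)$, with $\beta$ in a small closed interval around $\arccos(1/\sqrt3)$. Fix a nonzero invariant bump function $\psi_0\geq0$ supported near $e_3$. Take $\alpha_0$ so small that the discs of radius $5\alpha_0$ about the points of $Hp$ are disjoint from each other and from the support of $\psi_0$.

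Let $m$ be a large odd integer, and let $t_*$ be $T$ plus $m$ periods. Given $q\in[-R,R]^2$, take the solution of \eqref{ode} with $\arg w_j(t_*)=\eps q_j$ for $j=1,2$. The link of its cone, for $0\leq t\leq t_*$, is a chain of $m$ spheres starting at a waist. Move it by the rotation about $e_2$ taking $e_3$ to $p$.

On the last half neck, where $\alpha\geq\alpha_0$, the cone is a graph over $\R^3$. Its potential on $\S^2$ is $\eps(h_*+h_q+o(1))$, where in the rotated coordinates
\[
h_q=\tfrac12\big(q_1x_1^2+q_2x_2^2-(q_1+q_2)x_3^2\big),\qquad L_0h_*=0,\qquad h_*=\tfrac12\log\alpha+O(1).
\]
The function $h_*$ is independent of $q$. Its expansion follows from \eqref{first}, because a homogeneous potential equals $\frac12\langle\Re z,\Im z\rangle$.

Multiply the potential by $\chi$, and attach the $H$-images of the chain to $\S^2$. We obtain a Legendrian sphere $S$ with $g+1$ holes. Its angle is supported on the transition annuli, where
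\begin{equation}\label{err2}
\Theta(0)=\eps L_0\big(\chi(h_*+h_q)\big)+o(\eps).
\end{equation}

\subsection{The linear problem}
On the chains put $\varpi=e^{-5(t_*-t)/2}$, so that $\varpi\lesssim\alpha^{5/2}$. Elsewhere put $\varpi=\alpha=1$. Using the scale $\alpha$, define
\[
\|u\|=\sup\varpi^{-1}|u|_2,\qquad\|f\|'=\sup\varpi^{-1}\alpha^2|f|_0 .
\]
All functions are $H$-invariant. Write $E(q',\kappa)=\sum L_0(\chi h_{q'})+\kappa\psi_0$, summed over the chains.

\begin{Lem}\label{lin2}
For small $\eps$ and any $f$, there is a unique $(u,q',\kappa)$ such that
\[
(\Delta+6)u=f+E(q',\kappa),
\]
$u=0$ on $\partial S$, and $\partial_tu$ is orthogonal to $1,\cos\theta,\cos2\theta$ on each boundary circle. Moreover $\|u\|+|q'|+|\kappa|\lesssim\|f\|'$, uniformly in $m$.
\end{Lem}
\begin{proof}
We have added three unknowns and three conditions to a Dirichlet problem. The index is therefore zero, and it suffices to prove the estimate. If it fails, Schauder estimates give a sequence with $\eps\to0$, $\|f\|'\to0$ and $\sup|u|/\varpi+|q'|+|\kappa|=1$.

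On the central sphere, a subsequential limit satisfies $L_0(u-\sum\chi h_{q'})=\kappa\psi_0$, and $u=O(\alpha^{5/2})$ at $p$. Pairing with $Y$ gives $\kappa=0$, so $u-\sum\chi h_{q'}=cY$. The harmonic quadratic $cY+h_{q'}$ has zero $2$-jet at $p$, hence vanishes. Since $Y$ is not diagonal in the rotated coordinates, $c=0$ and $q'=0$. So this limit is zero.

The supremum of $|u|/\varpi$ is therefore approached further and further along a chain. After translating $t$ and normalizing, we get a nonzero solution with $|u|\lesssim e^{5t/2}$ of
\[
u_{tt}+u_{\theta\theta}+6\operatorname{sech}^2t\;u=0\qquad\text{or}\qquad u_{tt}+u_{\theta\theta}=0 .
\]
The domain is a full cylinder or, for the second equation, a half cylinder $t\geq0$ with our boundary conditions.

The Fourier modes of order at most two vanish, by the decay at $-\infty$ or because their Cauchy data vanish. A mode of order $j\geq3$ cannot grow like $e^{jt}$, so it decays at $+\infty$. For the second equation this forces it to vanish. For the first, it extends to a spherical harmonic of degree two, and again vanishes. This is a contradiction.
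\end{proof}

\subsection{The closing conditions}
\begin{proof}[Proof of Proposition \ref{links}]
We work with functions extended oddly across the mirrors. Since $\varpi\lesssim\alpha^2$, \eqref{Q} gives a uniform quadratic estimate in our norms. By Lemma \ref{lin2} and the contraction principle, there is $u$ with $\|u\|\lesssim\eps$ whose graph has angle $E(q',\kappa)$. The solution depends continuously on $(q,\beta,\eps,\eta)$.

By \eqref{err2} and Lemma \ref{lin2}, $|q'-\eps q|\leq C_0\eps$ for small $\eps$, with $C_0$ independent of $R$. Fix $R>C_0$. Any limit of $u/\eps+\sum\chi(h_*+h_q-h_{q'/\eps})$ has $L_0$ equal to $\pi\sum_{p'\in Hp}\delta_{p'}+\lim(\kappa/\eps)\,\psi_0$. Pairing with $Y$ gives
\[
\frac\kappa\eps\int\psi_0Y=-\pi(g+1)(3\cos^2\beta-1)+o(1).
\]
By \eqref{first} and \eqref{phase}, the phases of the boundary mirror satisfy
\begin{align*}
\Phi_1&:=\varphi_3+m\pi+\tfrac\pi6=\tfrac\pi6-(2m+1)\eps T(1+o(1)),\\
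\Phi_2&:=\varphi_1-\varphi_2=O(\eps)-\int_0^{t_*}\frac{2\eps\eta\,dt}{\alpha^4-\eta^2}.
\end{align*}
Let $\eps$ range over the interval on which $(2m+1)\frac\eps2\log\frac1\eps$ goes from $\pi/12$ to $\pi/3$. Let $\eta/\eps^{5/2}$ range over $[-1,1]$. At its endpoints the last integral has the sign of $\eta$ and size comparable to $m\eps^{3/2}\gg\eps$.

For large $m$, the five functions $q_1',q_2',\kappa,\Phi_1,\Phi_2$ thus have opposite signs on the corresponding faces of the parameter box. By the Poincar\'e--Miranda theorem they have a common zero. There the surface is special Legendrian. As $m$ is odd and $\sum\varphi_j=\pi/2$, all three phases equal $-\pi/6$ modulo $\pi$.

Every boundary circle therefore lies on the same mirror $e^{-i\pi/6}\R^3$, which is invariant under $\mathrm O_3$. Reflection gives a smooth closed surface of genus $g$, made of $2m(g+1)+2$ spheres. By \eqref{first}, a neck with parameter $\eta$ differs from a copy of $M_\infty$ by relative size $O(\eta/\eps)=O(\eps\alpha^{1/2})$. Together with $\|u\|\lesssim\eps$ and elliptic regularity, this proves thinness.

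The immersion is real analytic. If it were nowhere injective it would factor through a covering, and a point on a waist would share its image germ with a second point. The curvature there is of order $\eps^{-1/2}$, so the second point also has $\alpha\lesssim\sqrt\eps$. Such a point of the chain with axis $p$ lies within $O(\sqrt\eps)$ of $\C p$, and its component along $p$ has the phase of its waist up to $O(\eps)$. Different chains have different axes. Along one chain, these phases are separated by $\gtrsim\eps T$, by \eqref{phase}, since modulo $\pi$ they advance by only $\pi/3+o(1)$ in total. So both points lie on one neck. This is impossible, because each neck is embedded.
\end{proof}

\subsection{The cubic case}
Let $\mathcal O$ be the group of signed permutation matrices. For small $\delta>0$ put $\omega=ie^{3i\delta}$ and
\[
\sigma_3(z)=e^{-2i\delta}\diag(\omega,\omega,1)\,\bar z .
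\]
Define $\sigma_1,\sigma_2$ by permuting the coordinates.

\begin{Pro}\label{cubic}
For small $\delta$ there is an $\mathcal O$-invariant special Legendrian sphere $S$ with six holes, consisting of a central piece over $\R^3$ and six half necks as in Definition \ref{thin}, with $\delta=\eps T(1+o(1))$. The half necks at $\pm e_j$, and their models, end on the mirror of $\sigma_j$ and extend smoothly by reflection.
\end{Pro}
\begin{proof}
Repeat the construction with $H=\mathcal O$, $p=e_3$, $m=\eta=0$ and $q_1=q_2$. There is no invariant harmonic quadratic, so $\kappa$ and $\beta$ are absent. Only Fourier modes divisible by four occur, so Lemma \ref{lin2} holds with one extra unknown $q_1'=q_2'$ and one extra condition. The two equations $q_1'=0$ and $\varphi_3=-\delta$ are solved for $(q_1,\eps)$ as before. Then $\varphi_1=\varphi_2=\frac\pi4+\frac\delta2$, which gives the mirror of $\sigma_3$.
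\end{proof}

\section{The smoothing theorem}\label{sec:smooth}

\begin{The}\label{C}
Let $\Sigma$ belong to a thin sequence. If $\eps$ is sufficiently small, the cone over $\Sigma$ has a smoothing of rate $3/2$ which is an immersed open handlebody.
\end{The}

Theorem \ref{A} follows from this and Proposition \ref{links}. All estimates below are uniform in the number of necks.

\subsection{The approximate handlebody}
Let $\vartheta$ be a cutoff function vanishing on $[0,1]$ and equal to $1$ on $[2,\infty)$. Replace the cone over each neck by the graph of $d(\vartheta(s)x_3^2u_0)$ over the corresponding copy of $M$. The immersions $M$ and $M_\infty$ differ by relative size $O(x_3^{-2})$, and the graph over $M_\infty$ is special Lagrangian. So the angle of the new neck vanishes for $s\leq1$ and satisfies
\begin{equation}\label{neckerr}
|\Theta|_k\lesssim\eps\alpha^{1/2}x_3^{-2}.
\end{equation}
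On each of the two adjacent planes $\Pi_\pm$ we use the coordinates \eqref{prolate}, which turn $\chi$ into a cutoff function around the ray of the neck. Where $\alpha\geq\alpha_0$ the new neck has a potential over $\Pi_\pm$. We normalize it to vanish at the point $s=0$, $\alpha=2\alpha_0$.

Each neck receives eight parameters, namely affine functions $l_\pm$ on $\Pi_\pm$ with coefficients bounded by $R\eps$. There is a unique $v\in\C^3$ for which $\langle v,Jx\rangle$ is the linear part of $l_\pm$ on both planes. Their smallest angle is comparable to $\eps T$, so $|v|\lesssim R/T$. Translate the neck by $v$. With the appropriate additive constants, its potentials change by $l_\pm+O(R\eps(1+|x|)/T)$. Call the resulting potentials $h^l$.

Over each plane $\Pi$, glue the necks to the graph with potential
\[
\vartheta(|x|)h+\sum\chi\,\big(h^l-\vartheta(|x|)h\big).
\]
We call this piece, together with its half necks, a \emph{sheet}. The result is a Lagrangian $X_l$ asymptotic to the given cone. The sheets are $0$-handles and the necks $H^2\times[-T,T]$ are $1$-handles, so $X_l$ is an open handlebody.

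On the necks put $r=\cosh s$. Elsewhere put $r=D=1+|z|$, $\alpha=1$ and $|t|=T$. Define
\begin{gather*}
W=D^3r^{-3/2},\qquad\nu=\frac{\cosh(t/2)}{\cosh(T/2)}\asymp\alpha^{1/2},\qquad\mu=\frac1{T\cosh t}+\nu,\\
\|u\|=\sup\frac{|u|_2}W,\qquad\|f\|'=\sup\frac{\ell^2|f|_0}{W\mu}.
\end{gather*}
In the limit $\eps\to0$, $W$ is comparable to the power $3/2$ of the distance to the tips. For a collection $k$ of affine functions, two for each neck, let $|k|$ be the largest coefficient and put $\psi(k)=\sum\Delta_\Pi(\chi k_\pm)$. This function is supported where $2\alpha_0\leq\alpha\leq3\alpha_0$.

Let $\Theta_l$ be the angle of $X_l$. Where $\alpha\geq\alpha_0$, it is the Laplacian of the potential up to cubic terms, and the graph of $dh$ has angle zero. Hence in that region
\begin{equation}\label{bulkerr}
|\Theta_l|_k\lesssim(1+R)\eps/r,\qquad|\Theta_l-\psi(l)|\leq C_0\eps/r,
\end{equation}
where $C_0$ is independent of $R$ once $\eps$ is small.

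\subsection{The linear problem}
Call $u$ \emph{normalized} if $u$ and $du$ vanish at the origin of every sheet and, on every neck, $u$ is orthogonal to $\mathcal K$ in $L^2(\{|y|\leq1,|t|\leq1\})$.

\begin{Pro}\label{lin3}
For small $\eps$ and $\|f\|'<\infty$, there are a unique normalized $u=Gf$ of finite norm and a unique $k$ with $\Delta u=f+\psi(k)$. They satisfy
\begin{gather}
\|u\|+|k|\lesssim\|f\|',\label{est}\\
e^{-|t|/2}Dr^{-3/2}\,|du|_1\leq o(1)\,W\|f\|'.\label{gain}
\end{gather}
\end{Pro}
\begin{proof}
Suppose \eqref{est} fails. By Schauder estimates there is a sequence with $\eps\to0$, $\|f\|'\to0$ and $\sup|u|/W+|k|=1$.

\emph{Step 1: the sheets.} Along any sequence of sheets we get a subsequential limit $u$ on $\R^3$ minus finitely many rays. It is locally bounded and the rays have zero capacity. So $u-\sum\chi k$ is entire harmonic with growth $O(|x|^{3/2})$. It is therefore affine, and by the normalization it is zero. As $u$ vanishes to order $3/2$ at each tip, $k=0$. Thus $|k|\to0$, and $u\to0$ uniformly wherever $r$ and $1/\alpha$ are bounded.

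\emph{Step 2: the necks.} Let $\phi(t)$ solve $\phi''=-1/(T\cosh t)$ with $\phi(\pm T)=1$. Then $1\leq\phi\leq3$. On $\mathcal T=\{\nu\coth^{1/2}s\leq c\}$, with $c$ a small constant, put
\[
B=W_0\,(\phi-\nu\coth^{1/2}s),\qquad W_0=\sinh^3s\,\cosh^{-3/2}s .
\]
There $B\asymp W_0\asymp W$. We have
\[
\partial_t^2B=-W_0\Big(\frac1{T\cosh t}+\frac\nu4\coth^{1/2}s\Big),\qquad
|\alpha^2\Delta_{H^2}B|\lesssim W_0\,(\nu\coth^{1/2}s)^4 .
\]
The metric of $X_l$ differs from that of $M$ by relative size $O(\eps\nu)$. So \eqref{lap} gives $\ell^2\Delta B\leq-\frac18\mu W_0$.

For fixed $\eps$, the function $e^{\gamma s}B$ is still a supersolution when $\gamma>0$ is small. The maximum principle therefore applies on the unbounded set $\mathcal T$, and gives
\[
\sup_{\mathcal T}|u|/W\lesssim\|f\|'+\sup_{\partial\mathcal T}|u|/W .
\]

\emph{Step 3: rescaling.} It follows that $|u|/W$ is bounded below at some points outside the sets $\mathcal T$. There $\alpha\gtrsim\min(1,s)$. After passing to a subsequence, Step 1 leaves three cases:
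\begin{enumerate}
\item[(a)] $\alpha\gtrsim1$ and $r\to\infty$;
\item[(b)] $D\asymp\alpha\to0$ and $|t|\to\infty$;
\item[(c)] $D\asymp\alpha\to0$ and $t$ is bounded.
\end{enumerate}
Rescale by $\ell$ and divide $u$ by the value of $W$ at these points. In cases (a) and (b) the limit is a nonzero harmonic function on $\R^3$ minus rays, with $|u|\lesssim|x|^{3/2}$ for all $x$. It extends across the rays, and no such entire function exists. In case (c) the limit is a nonzero element of $\mathcal K$. By the normalization it vanishes on an open set, which contradicts analyticity. This proves \eqref{est}.

\emph{Step 4: the gain.} The factor $e^{-|t|/2}Dr^{-3/2}$ tends to zero unless $t$ is bounded and $s$ stays in a compact subset of $(0,\infty)$. In that case, with $\|f\|'=1$, the rescaled limit of $u$ is bounded on $\R\times\mathrm{Cat}$. It is harmonic because $\mu\to0$, hence constant by Lemma \ref{liou}. Schauder estimates give $|du|_1\to0$, which proves \eqref{gain}.

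\emph{Step 5: existence.} Fix $\eps$, and let $n_0$ and $n_1$ be the numbers of sheets and necks. We use the following standard fact \cite{LM,Ma}. On an asymptotically conical $3$-manifold, let $\gamma>0$ be such that $\gamma(\gamma+1)$ is not an eigenvalue of the link. Then $\Delta\colon C^2_\gamma\to C^0_{\gamma-2}$ is onto, and the dimension of its kernel is the number of eigenvalues below $\gamma(\gamma+1)$.

Cut off the affine functions on each sphere of $\Sigma$ linearly in $t$ along its half necks. These test functions show that $\Sigma$ has at least $4n_0$ eigenvalues below $2+o(1)$. Choose an admissible $\gamma\in(\frac54,\frac32)$.

For compactly supported $f$, the solutions $(u,k)$ with $u\in C^2_\gamma$ form an affine space of dimension at least $4n_0+8n_1$. By Lemma \ref{liou}, normalization imposes at most $4n_0+8n_1$ linear conditions. By \eqref{est} these conditions are injective on homogeneous solutions, so they can be met. The general case follows by exhaustion and \eqref{est}.
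\end{proof}

\subsection{A first correction}
A function with $\|u\|\asymp\eps$ can have relative size of order one at a waist. We therefore remove the leading error explicitly. Constants may now depend on $R$, unless stated otherwise.

\begin{Lem}\label{corr}
There are $u_1$ and $k^1$ with
\[
|du_1|_1\lesssim\eps W(T^{-1}+\alpha),\qquad\|\Theta_l+\Delta u_1+\psi(k^1)\|'\lesssim\eps/T,\qquad|k^1+l|\leq C_1\eps,
\]
where $C_1$ is independent of $R$.
\end{Lem}
\begin{proof}
On each sheet, cut $\Theta_l$ off between $|t|=T/2+1$ and $|t|=T/2$, and project it to a function $f_\Pi$ on $\Pi$. By \eqref{neckerr} and \eqref{bulkerr}, $f_\Pi$ is $O(\eps)$ in $C^0_{-1/2}(\Pi)$. Here the factor $\alpha^{1/2}$ gives H\"older continuity across the rays.

Solve $\Delta_\Pi\tilde U=-f_\Pi$ in $C^2_{3/2}(\Pi)$, with $\tilde U$ and $d\tilde U$ zero at the origin. Let $k^1$ consist of the $1$-jets of $\tilde U$ at the projections of the tips. The part $\psi(l)$ of $f_\Pi$ contributes exactly $-\sum\chi l$ to $\tilde U$. This gives the bound on $k^1+l$.

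Put $U=\tilde U-\sum\chi k^1$, and extend $U$ to $\C^3$ by orthogonal projection. It vanishes to second order at the tips. On the whole of each adjacent neck we therefore have
\begin{equation}\label{U}
|U|\lesssim\eps W,\qquad|dU|_1\lesssim\eps\alpha W .
\end{equation}

Define $u_1=U$ away from the necks, and $u_1=\phi_+U_++\phi_-U_-$ on each neck, where $U_\pm$ come from its two sheets. Here $\phi_-(t)=\phi_+(-t)=1-\phi_+(t)$. The function $\phi_+$ is affine where $\alpha\leq\alpha_0$, equals $1$ where $t>0$ and $\alpha\geq\frac32\alpha_0$, and has derivatives of size $O(1/T)$. The bound on $du_1$ follows from \eqref{U}.

By \eqref{lap}, $\ell^2|\Delta\phi_\pm|_0\lesssim\nu/T$. So the terms of $\ell^2\Delta u_1$ containing derivatives of $\phi_\pm$ are $O(\eps W\nu/T)$. The same bound holds for the remaining errors, as we check for $U_+$.

For $|t|\leq T/2+1$ we have $\alpha\lesssim\nu/T$, and \eqref{U} and \eqref{neckerr} suffice. For $t\leq-T/2$ we use $\phi_+\lesssim(1+T-|t|)/T$ and $\alpha(1+T-|t|)\lesssim\nu$. For $t\geq T/2$ the same bound applies to $1-\phi_+$. In this last region, and on the rest of the sheet, the slope over $\Pi_+$ is $O(\sqrt\eps)$. Hence there
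\[
\ell^2|\Delta U_++f_{\Pi_+}+\psi(k^1)|_0\lesssim\eps^{3/2}\alpha W .\qedhere
\]
\end{proof}

\subsection{The solution}
\begin{proof}[Proof of Theorem \ref{C}]
A form with $|\zeta|_1\lesssim\eps W(T^{-1}+\alpha)$ has relative size at most a constant times
\begin{equation}\label{rel}
e^{-2|t|}(T^{-1}+\alpha)\,Dr^{-3/2}\lesssim\mu\,e^{-|t|/2}Dr^{-3/2}.
\end{equation}
For two such forms, \eqref{Q} gives
\begin{equation}\label{Q3}
\|Q(\zeta)-Q(\zeta')\|'\lesssim\sup e^{-|t|/2}Dr^{-3/2}\,|\zeta-\zeta'|_1/W .
\end{equation}
In particular $\|Q(du_1)\|'\lesssim\eps/T$. By Lemma \ref{corr}, $\mathcal E=\Theta(du_1)+\psi(k^1)$ satisfies $\|\mathcal E\|'\leq C_2\eps/T$.

On the ball $\|f\|'\leq2C_2\eps/T$ consider the map
\[
f\longmapsto-\mathcal E-Q(du_1+dGf)+Q(du_1).
\]
By \eqref{est}, \eqref{gain} and \eqref{Q3}, its Lipschitz constant is $o(1)$. So it has a unique fixed point, and there
\[
\Theta(du_1+dGf)=\psi(k-k^1),\qquad|k|\lesssim\eps/T .
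\]

For fixed $\eps$, the manifolds $X_l$ vary continuously in $C^\infty_{\mathrm{loc}}$. Uniqueness and the Arzel\`a--Ascoli theorem show that $k-k^1$ is continuous in $l$. It differs from $l$ by at most $(C_1+1)\eps$. Take $R>C_1+1$. Brouwer's theorem then gives $l$ with $k=k^1$.

The corresponding graph is special Lagrangian, and smooth by elliptic regularity. Its potential is $O(r^{3/2})$, so it is asymptotic to the cone with rate $3/2$.
\end{proof}

\begin{Rem}\label{equi}
By \eqref{rel} and elliptic regularity, the smoothing is a graph over the translated copies of $M$ of relative size $O(e^{-2|t|}(T^{-1}+\alpha))$, with all rescaled derivatives. Where $\alpha\gtrsim1$ it has relative size $O(\eps)$ over the planes. If a finite group of unitary and anti-unitary maps preserves the data of Definition \ref{thin}, every step is equivariant. Applying Brouwer's theorem to the invariant parameters gives an equivariant smoothing.
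\end{Rem}

\section{Embeddedness of the links and the smoothings}\label{sec:emb}

Let $n$ be large and odd, and apply Proposition \ref{cubic} with $\delta=\pi/(6n)$. Then $\omega^2=e^{i\pi(n+1)/n}$ is a primitive $n$th root of unity. Let $K$ be generated by the reflections $k_j\colon z_j\mapsto-z_j$, and let $\Gamma=\langle K,\sigma_1,\sigma_2,\sigma_3\rangle$. The subgroup $K$ is central, and
\[
\sigma_1\sigma_3=\diag(\bar\omega,1,\omega),\qquad\sigma_2\sigma_3=\diag(1,\bar\omega,\omega).
\]
Hence $\Gamma/K\cong\Z_n^2\rtimes\Z_2$. The unitary elements of $\Gamma$ are diagonal with determinant $\pm1$. The anti-unitary ones have the form $z_j\mapsto e^{-2i\delta}\omega_j\bar z_j$ with $\omega_j^{2n}=1$.

Glue the copies $\gamma S$, $\gamma\in\Gamma/K$, by attaching $\gamma S$ to $\gamma\sigma_jS$ along the two waists on the $j$th axis. This gives a connected surface $\Sigma_n$ with $2n^2$ spheres and $6n^2$ necks, hence of genus $4n^2+1$. The sequence $\Sigma_n$ is thin. Let $F\colon N\to\C^3$ be its smoothing, equivariant under $\Gamma$ and $\mathcal O$, and let $X\subset N$ be the sheet over $\R^3$.

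For $\gamma\in\{\frac12,2\}$ put $B_\gamma=r^\gamma(1-\nu)$ on the necks. Since $|dB_\gamma|_1\lesssim r^\gamma\nu$, formula \eqref{lap} and Remark \ref{equi} give
\begin{equation}\label{Bg}
\ell^2\Delta B_\gamma\leq-\tfrac18r^\gamma\nu\qquad\text{on }\{\nu\leq c\}\subset N,
\end{equation}
for a small constant $c$.

\subsection{Locating the self-intersections}
\begin{Lem}\label{mod}
The following hold on $X$, and also on the cone over $S$.
\begin{enumerate}
\item $F_j$ vanishes exactly on the fixed set of $k_j$, and $(|F_1|,|F_2|,|F_3|)$ separates the orbits of $K$.
\item At each interior point with $F\neq0$, some $F_j$ is nonzero with argument in $(-\delta,\delta)$ modulo $\pi$.
\end{enumerate}
\end{Lem}
\begin{proof}
By symmetry, the neck at $e_3$ was translated by $\tau e^{-i\delta}e_3$, with $\tau=O(1/T)$ real.

(1) The function $F_j$ is odd under $k_j$. By Remark \ref{equi}, its quotient by the corresponding coordinate of the translated model, or of the plane, is smooth and close to $1$. So $\xi_j=\pm|F_j|$, with the sign of $x_j$, is smooth and has the stated zero set.

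In rescaled $C^2$ norms, $\xi$ lies within $o(\ell)$ of a map $\xi^0$ which is \eqref{prolate} plus $\tau e_3$ on this neck, and similarly on the others, and is the real projection away from the necks. The map $\xi^0$ identifies $X$ with the complement $P\subset\R^3$ of six solid hyperboloids, and $\ell$ is comparable to the distance to their focal rays.

Both maps are even in $t$, because the mirrors preserve $|z_j|$. Near the waists we may therefore use $t^2$ as a coordinate, in which $\xi^0$ is a diffeomorphism up to the boundary. It follows that $\xi\circ(\xi^0)^{-1}$ moves points by $o(\ell)$ and has derivative $\mathrm{Id}+o(1)$. Two points with the same image are $o(\ell)$ apart. They can be joined in $P$ by a path of length comparable to their distance, so they coincide. The same proof applies to the cone.

(2) Where $\nu\geq c$ we have $|\Im F|\lesssim\eps|\Re F|$. The largest coordinate then has argument $O(\eps)=o(\delta)$ modulo $\pi$.

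On the part $\{\nu\leq c\}$ of the half neck at $e_3$, consider the harmonic functions $\Im(e^{i\delta}F_3)$ and $-\Im(e^{-i\delta}F_3)$. They are positive where $\nu=c$. They are nonnegative on the waist, where $F_3\in e^{-i\delta}\R_{>0}$. They grow linearly, so the maximum principle with the barrier $B_2$ shows that they are positive in the interior. On the cone they are nonnegative by passage to the limit, and positive in the interior by the strong maximum principle.
\end{proof}

The preimage in $N$ of the $j$th complex axis is a finite disjoint union of closed curves, which we call \emph{$j$-loops}. Each runs through the two sheets $\gamma X$ and $\gamma\sigma_jX$. We say that $\gamma X$ is \emph{even} or \emph{odd} according as $\gamma$ is unitary or anti-unitary. At a point of a loop the tangent plane is invariant under two of the $k_i$. It is therefore a product $L_1\times L_2\times L_3$ of real lines in the three factors $\C$.

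\begin{Pro}\label{axes}
The surface $\Sigma_n$ is embedded. Distinct points of $N$ with the same image lie on loops. If their tangent planes share the line $L_j$, the points lie on distinct $j$-loops.
\end{Pro}
\begin{proof}
Suppose $\gamma F(p)=F(p')\neq0$ with $p,p'\in X$. By Lemma \ref{mod}(1) we may assume $p'=p$, after changing $\gamma$ by an element of $K$.

If $\gamma$ is anti-unitary, every nonzero $F_j(p)$ has argument in $-\delta+\frac\pi{2n}\Z=-\delta+3\delta\Z$. By Lemma \ref{mod}(2), $p$ lies on a waist, and we may replace $\gamma$ by the corresponding $\gamma\sigma_j$. So assume that $\gamma$ is unitary.

If two coordinates of $F(p)$ are nonzero, two entries of $\gamma$ equal $1$. Then $\gamma\in K$ and $\gamma p=p$. On the cone this case always occurs, since $S$ misses the axes. Hence $\Sigma_n$ is embedded.

Otherwise $F(p)$ lies on, say, the third axis. If $\gamma p\neq p$, then $\gamma=\diag(\omega',\pm\bar\omega',1)$ with $\omega'\neq\pm1$. The two tangent planes share only $L_3$. The two sheets are distinct and have the same parity, so their $3$-loops are distinct.

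Finally, the tangent plane of $X$ at the origin is $\R^3$, by $\mathcal O$-invariance. Since $2\delta\notin\frac\pi n\Z$, sheets of opposite parity share no line there. Distinct sheets of equal parity have no loop in common.
\end{proof}

\subsection{Varying the periods}
On any threefold in $\C^3$ with mean curvature vector $\vec H$,
\begin{equation}\label{univ}
\Delta|z-z_0|^{-1/2}\leq-\tfrac14|z-z_0|^{-5/2}+\tfrac12|\vec H|\,|z-z_0|^{-3/2}.
\end{equation}
Take $z_0\notin F(N)$. Exhaustion and the maximum principle show that $\Delta\colon C^2_{-1/2}(N)\to C^0_{-5/2}(N)$ is an isomorphism.

\begin{Lem}\label{forms}
For each $j$-loop there is a closed and coclosed $1$-form $\zeta$ on $N$, invariant under the $k_i$ with $i\neq j$, such that $|\zeta|_1\lesssim r^{1/2}$. It satisfies $\ell|\zeta|\gtrsim1$ on this loop, and $\ell|\zeta|=o(1)$ on all other $j$-loops, as $n\to\infty$.
\end{Lem}
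\begin{proof}
Consider the $3$-loop through $X$, and call its two necks special. In the coordinates \eqref{prolate}, let $\phi=\operatorname{artanh}\sqrt{1-\alpha^2}$, extended oddly in $x_3$. This function is harmonic on $\R^3$ minus the two rays at $\pm e_3$, and $d\phi=\mp dt$ when $\eps=0$.

Transfer $\phi$ to $X$ by the real projection. On the special necks, interpolate in $\alpha_0\leq\alpha\leq2\alpha_0$ to a constant $\mp t$. On the other necks $|\phi|_2\lesssim\alpha$, and we cut $\phi$ off near $|t|=T/2$. Extend its differential oddly to $\sigma_3X$, and by zero to the other sheets. This gives a smooth closed form $\tilde\zeta$, odd under pullback by $\sigma_3$ and $k_3$, with $\ell|\tilde\zeta|\gtrsim1$ on the loop.

Let $\tilde\mu=\nu+e^{-|t|}$ on the special necks and $\tilde\mu=\nu$ elsewhere. By \eqref{lap} and Remark \ref{equi}, $\ell^2|\operatorname{div}\tilde\zeta|_0=o(1)\tilde\mu$.

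We claim that every $u\in C^2_{1/2}$ which is odd under $\sigma_3$ and $k_3$ satisfies
\begin{equation}\label{odd}
\sup r^{-1/2}|u|\lesssim\sup r^{-1/2}\tilde\mu^{-1}\ell^2|\Delta u|,
\end{equation}
uniformly in $n$. On $\{\nu\leq c\}$ we use the barrier $B_{1/2}$. On the halves of the special necks, where $u=0$ at the waist, we use $B_{1/2}+r^{1/2}(1-e^{-|t|})$ instead. If \eqref{odd} failed, $r^{-1/2}|u|$ would thus be comparable to its supremum at points with $\nu\geq c$. After rescaling if $r\to\infty$, we would get a nonzero entire harmonic function on $\R^3$ of growth at most $1/2$ which is odd in $x_3$. This is impossible.

For compactly supported right sides with these symmetries, the decaying solution exists and shares them. By exhaustion and \eqref{odd}, we can solve $\Delta u=-\operatorname{div}\tilde\zeta$ with $|u|_2=o(1)r^{1/2}$ and $u$ invariant under $k_1,k_2$. Take $\zeta=\tilde\zeta+du$.
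\end{proof}

From now on $n$ is fixed and large. Let $V$ be the span of the forms of Lemma \ref{forms}. For small $\zeta\in V$ we have $Q(\zeta)=O(r^{-3})$. The implicit function theorem gives $u\in C^2_{-1/2}$, of quadratic order in $\zeta$, with $\Theta(\zeta+du)=0$. We obtain a smooth family $F_\zeta$ of smoothings of the same cone, with variation fields $J\zeta^\sharp$.

\begin{Lem}\label{gen}
For almost every small $\zeta\in V$, the self-intersections of $F_\zeta$ are finitely many transverse double points.
\end{Lem}
\begin{proof}
Since $F$ is an immersion and the link is embedded, the pairs and triples of distinct points with the same image form compact sets. Those of $F_\zeta$ lie near them. At such a $d$-tuple, $d\in\{2,3\}$, consider the differential at $\zeta=0$ of
\[
(p_1,\dots,p_d,\zeta)\longmapsto\big(F_\zeta(p_i)-F_\zeta(p_1)\big)_{i\geq2}\in\C^{3(d-1)}.
\]
At a point of a $j$-loop, the forms belonging to $j$-loops are tangent to the loop, by symmetry. Their variation fields thus lie in the $j$th factor $\C$ and are normal to $L_j$. If the points lie on distinct $j$-loops, Lemma \ref{forms} lets us prescribe these normal variations independently. The image of the differential then contains the whole $j$th block $\C^{d-1}$.

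Let $d=2$. For each $j$, either the two lines $L_j$ differ or, by Proposition \ref{axes}, the $j$-loops are distinct. So the differential is onto.

Let $d=3$. If the three lines $L_j$ are not all equal, tangential variations give rank three in the $j$th block. If they are equal, the $j$-loops are distinct and the rank is four. Moreover the three points lie on distinct $j$-loops for at least one $j$. Away from the origin this is Proposition \ref{axes}. At the origin, at most two of the three pairs of sheets have opposite parity, and each such pair shares a loop for at most one $j$. The total rank is therefore at least $10>\dim N^3$.

Sard's theorem now proves the claim.
\end{proof}

\subsection{Proof of embeddedness}
It remains to remove the double points. This is the gluing of Butscher \cite{Bu}, Joyce \cite{J4} and Pacini \cite{P}. We include the argument because our end has positive rate.

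\begin{proof}[Proof of Theorem \ref{B}]
Let $N'$ be given by Lemma \ref{gen}, with double points $z_i$. If there are none, we are done. Two transverse special Lagrangian planes in $\C^3$, suitably ordered, have characteristic angles adding up to $\pi$. So there is an embedded special Lagrangian Lawlor neck $\S^2\times\R$ asymptotic to them, with potentials $O(|x|^{-1})$ on its ends \cite{La}, \cite[Section 9]{J4}.

Insert at each $z_i$ such a neck, dilated by a small factor $\tau$. The branches of $N'$ have potentials $O(|x|^3)$ over their tangent planes, and we interpolate where $|x|\asymp\tau^{3/4}$. The result is an embedded Lagrangian. The distance $\rho\gtrsim\tau$ to the set $\{z_i\}$ is a scale for it, and its normal injectivity radius is $\gtrsim\rho$. Its angle is supported on the interpolation annuli. There $|\Theta|_1\lesssim\tau^{3/4}$, and hence $|\vec H|\lesssim1$.

By \eqref{univ}, $\sum_i|z-z_i|^{-1/2}$ is a barrier, uniformly in $\tau$. So $\Delta$ has a uniformly bounded inverse for the norms $\sup\rho^{1/2}|u|_2$ and $\sup\rho^{5/2}|f|_0$. In these norms the angle is $O(\tau^{21/8})$, and the constant in the quadratic estimate \eqref{Q} is $O(\tau^{-5/2})$. Since $21/8>5/2$, the contraction principle gives a special Lagrangian graph of relative size $O(\tau^{1/8})$.

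This graph is properly embedded. The correction decays at infinity, so the graph is a smoothing of the cone over $\Sigma_n$. By Proposition \ref{axes}, $\Sigma_n$ is embedded.
\end{proof}

\end{document}
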